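\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\e}{\varepsilon}
\newcommand{\se}{\sqrt\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbf U}
\newcommand{\Us}{\mathbf U_s}
\newcommand{\ue}{\mathbf u_e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
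\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Steady Prandtl expansions of arbitrary length]{Steady Prandtl Boundary Layer Expansions on Intervals of Arbitrary Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gao and Zhang justified the steady Prandtl expansion around a non-shear Euler flow in $(0,L)\times\R_+$ for small $L$. We remove the restriction on $L$. The expansion is valid on every interval $[0,L]$ on which the Prandtl layer is smooth and has not separated, without monotonicity, concavity or a favourable pressure gradient. Outside a discrete set of lengths, determined by the Euler flow alone, the solution takes exactly the Dirichlet data of any given expansion of sufficient order. At an exceptional length the uniform linear estimate fails, and the inflow data are corrected by a finite-dimensional term which can be made smaller than any given power of the viscosity.
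\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega=\Omega_L=(0,L)\times(0,\infty)$. This paper concerns steady flows $\U^\e=[U^\e,V^\e](X,Y)$ of small viscosity $\e$ along the wall $Y=0$:
\begin{equation}\label{NS}
\U^\e\cdot\na\U^\e-\e\Delta\U^\e+\na P^\e=0,\quad \dv\U^\e=0\quad\text{in }\Omega,\qquad \U^\e|_{Y=0}=0 .
\end{equation}
Away from the wall such a flow should be close to a solution $\ue=[u_e,v_e]$ of the Euler equations
\begin{equation}\label{Euler}
\ue\cdot\na\ue+\na p_e=0,\quad \dv\ue=0\quad\text{in }\Omega,\qquad v_e|_{Y=0}=0 .
\end{equation}
The Euler flow slips along the wall. Prandtl's theory removes the slip by a layer which, in the variables $x=X$, $y=Y/\se$, solves
\begin{equation}\label{Prandtl}
\left\{\begin{aligned}
&u_pu_{px}+v_pu_{py}-u_{pyy}=(u_eu_{eX})(x,0),\qquad u_{px}+v_{py}=0,\\
&u_p|_{y=0}=v_p|_{y=0}=0,\qquad u_p|_{y\to\infty}=u_e(x,0).
\end{aligned}\right.
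\end{equation}
With $u_b=u_p-u_e(x,0)$, the expansion to be justified is
\begin{equation}\label{exp}
U^\e\approx u_e(X,Y)+u_b(X,Y/\se),\qquad V^\e\approx v_e(X,Y).
\end{equation}

For time-dependent flows the corresponding expansion holds for analytic data \cite{SC}, for initial vorticity supported away from the wall \cite{Mae}, and near suitable shear layers in Gevrey classes \cite{GMM}. It can be unstable in Sobolev spaces \cite{Gre}.

In the steady case, Guo and Nguyen \cite{GN} treated a moving plate with small $L$, and Iyer \cite{I} allowed Euler flows close to a shear flow. For a wall at rest, Guo and Iyer \cite{GI} proved \eqref{exp} for shear Euler flows and small $L$. Gao and Zhang imposed Dirichlet data on all of $\p\Omega$ and proved \eqref{exp} for small $L$, first when $v_e$ is small \cite{GZ1} and then for general Euler flows \cite{GZ2}. The results on long intervals use additional structure. In \cite{GZ1}, $L$ is arbitrary if the Euler flow is a shear flow, or close to one, and the layer is monotone and concave. Iyer and Masmoudi \cite{IM} reached $L=\infty$ for the flow $[1,0]$ and layers near the Blasius profile. Gao and Xin \cite{GX} treated convergent channels, where the pressure is favourable, and strong suction is considered in \cite{MWWWW}. Forced periodic problems are studied in \cite{GM,CWZ}. The recent axisymmetric result \cite{GLMZ} again requires $L$ to be small.

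Here $L$ is arbitrary. We assume that the Euler flow satisfies
\begin{equation}\label{HE}
u_e\ge c_0>0,\qquad |\ue|\le C_0,\qquad \na\ue\in H^\infty:=\textstyle\bigcap_m H^m(\Omega).
\end{equation}
Let $\cS$ be the space of smooth functions on $[0,L]\times[0,\infty)$ which, with all their derivatives, decay faster than any power of $y$. We assume that the Prandtl layer is smooth and attached:
\begin{equation}\label{HP}
u_b\in\cS,\qquad u_p(x,y)>0\ \text{ for }y>0,\qquad u_{py}(x,0)>0\qquad(0\le x\le L).
\end{equation}
Both conditions follow from the hypotheses of \cite[Theorem 1.1]{GZ2}.

Write $\{a,b\}=a_Yb_X-a_Xb_Y$. The field $[\Psi_Y,-\Psi_X]$ solves the equations in \eqref{NS}, for some pressure, exactly when
\[
\cN(\Psi):=\{\Psi,\Delta\Psi\}-\e\Delta^2\Psi=0 .
\]
Put $\psi^0=\int_0^Yu_e$ and $\phi^0=-\int_y^\infty u_b$. An \emph{approximate solution of order $\sigma$} is a family $\Us=[U_s,V_s]=[\Psi_{sY},-\Psi_{sX}]$ such that
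\begin{equation}\label{app}
\begin{gathered}
\Psi_s=\psi^0(X,Y)+\se\,\phi^0(X,y)+\se\,\psi_\e(X,Y)+\e\,\phi_\e(X,y),\\
\Us|_{Y=0}=0,\qquad \|\cN(\Psi_s)\|_{H^{-1}(\Omega)}\le C\e^\sigma,
\end{gathered}
\end{equation}
with $\psi_\e$ bounded in $H^\infty$ and $\phi_\e$ bounded in $\cS$. The second-order expansion used in \cite{GZ2} has this form, with $\sigma=3/2$.

\begin{theorem}\label{main}
Let $L>0$ be arbitrary, and assume \eqref{HE} and \eqref{HP}. Then approximate solutions of every order exist. There are an integer $d=d(L)\ge0$ and functions $g_1,\dots,g_d\in C_c^\infty(0,\infty)$, depending only on $L$ and the Euler flow, with the following property.

For each approximate solution of order $\sigma>5/4$ there are $\e_0,C>0$ such that, for $0<\e\le\e_0$, problem \eqref{NS} has a solution with $\U^\e-\Us\in H^2(\Omega)$ and
\begin{equation}\label{conv}
\|U^\e-u_e-u_b\|_{L^\infty}+\|V^\e-v_e\|_{L^\infty}\le C\se,\qquad \|\U^\e-\Us\|_{L^\infty}\le C\e^{\sigma-3/4}.
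\end{equation}
Its values on the lateral sides are
\begin{equation}\label{BC}
\U^\e|_{X=0}=\Us|_{X=0}-\Big[0,\sum_{j=1}^d c_j^\e g_j\Big],\qquad \U^\e|_{X=L}=\Us|_{X=L},
\end{equation}
where $|c_j^\e|\le C\e^\sigma$.
\end{theorem}

The integer $d(L)$ is the dimension of a space of solutions of the adjoint linearized Euler equation, defined in \eqref{K}. When $d(L)=0$ there is no correction, and \eqref{BC} is the boundary condition of \cite{GZ2}. The next theorem shows that this is the normal situation. It also determines when the linear estimate of \cite[Proposition 3.1]{GZ2} holds.

\begin{theorem}\label{main2}
Assume \eqref{HE}.
\begin{enumerate}
\item[(i)] There is $c_*=c_*(c_0,C_0)>0$ such that $d(L)=0$ if $L(\|\na v_e\|_{L^\infty}+\|v_eu_{eY}\|_{L^\infty})\le c_*$. In particular $d(L)=0$ for every $L$ if the Euler flow is a shear flow.
\item[(ii)] If \eqref{Euler} and \eqref{HE} hold in $\Omega_{L_0}$, then $\Sigma=\{L\in(0,L_0):d(L)>0\}$ has no accumulation point in $[0,L_0)$.
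\item[(iii)] Assume also \eqref{HP}, and fix an approximate solution. The estimate
\begin{equation}\label{unif}
\|\U\|_{L^2}+\se\|\na\U\|_{L^2}\le C\|\mathbf F\|_{L^2}
\end{equation}
holds for all divergence-free solutions $\U\in H^2\cap H_0^1$ of
\[
\Us\cdot\na\U+\U\cdot\na\Us-\e\Delta\U+\na P=\mathbf F,
\]
with $C$ independent of small $\e$, if and only if $d(L)=0$.
\end{enumerate}
\end{theorem}

Oleinik's solutions of \eqref{Prandtl} are global under a favourable pressure gradient \cite{OS}, and can separate under an adverse one \cite{DM,SWZ}. For smooth layers, Theorem \ref{main} covers every length short of separation in both cases. It goes beyond \cite{GZ1} even for $\ue=[1,0]$, since the layer need not be monotone or concave. The constants depend on $L$, and nothing is claimed at the separation point or for $L=\infty$. We do not decide whether $\Sigma$ is nonempty for some Euler flow.

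The proof uses the quotient $G=\Phi/U_s$ of the stream-function of the remainder, which Gao and Zhang introduced in \cite{GZ1}, building on \cite{GI}. We also follow \cite{GZ2} in estimating the derivative along the flow separately, away from the wall. The weights $L-X$ and $X(L-X)$ used there produce errors of relative size $L$. We use $e^{-\lambda X}$ instead. For large $\lambda$ this weight absorbs every term produced by the layer, at the cost of a large multiple of $\|G\|_{L^2}^2$. That term is locally compact and cannot concentrate in the layer, so the only remaining obstruction is inviscid. We apply this argument to the adjoint operator and obtain the remainder by duality. Compactness arguments appear in other boundary layer problems in \cite{GI2,JT}, and \cite{JT} also uses test functions adapted to the layer. Our limit problem is a linearization of the Grad--Rubin problem, see \cite{AV}. To show that $\Sigma$ is discrete we use the analyticity of streamlines, which we prove by a localized form of the parameter argument of Constantin and Escher \cite{CE}.

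Section 2 collects the properties of the approximate solution. Section 3 studies the limit problem, and Section 4 solves the linearized Navier--Stokes problem. The theorems are proved in Section 5. The Appendix constructs the higher-order profiles.

\section{Construction of the approximate solution}

The existence statement in Theorem \ref{main} is the following proposition, proved in the Appendix.

\begin{proposition}\label{construct}
Assume \eqref{HE} and \eqref{HP}, and let $N\ge1$. There are $\psi^1,\dots,\psi^{N+1}\in H^\infty$ and $\phi^1,\dots,\phi^N\in\cS$, independent of $\e$, such that
\begin{equation}\label{series}
\Psi_s=\sum_{j=0}^{N+1}\e^{j/2}\psi^j(X,Y)+\sum_{j=0}^N\e^{(j+1)/2}\phi^j(X,y)
\end{equation}
defines an approximate solution of order $(N+1)/2$.
\end{proposition}

\noindent\textbf{Notation.} We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $\la\cdot,\cdot\ra$ for its inner product and for duality pairings. By Poincar\'e's inequality in $X$, $\|\na\cdot\|$ is an equivalent norm on $H_0^1$. The dual norm is $\|\cdot\|_{-1}$. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $L$ and the profiles, but not on $\e$, which is always small. We fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\eta_R=1-\chi(\cdot/R)$. Hardy's inequality $\|H/Y\|_{L^2_Y}\le2\|H_Y\|_{L^2_Y}$, for $H$ vanishing on the wall, is used freely.

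We need two standard elliptic facts.
\begin{enumerate}
\item[(F1)] If $A$ is a symmetric, uniformly positive matrix, bounded on $\overline\Omega$ with all its derivatives, then $\dv(A\na\cdot)$ is an isomorphism $H_0^1\to H^{-1}$ and $H^2\cap H_0^1\to L^2$.
\item[(F2)] If $\Phi\in H_0^2$ and $\Delta^2\Phi\in H^{-1}$, then $\|\Phi\|_{H^3}\lesssim\|\Delta^2\Phi\|_{-1}+\|\Phi\|_{H^2}$.
\end{enumerate}
On bounded convex polygons these regularity results are in \cite[Chapters 3 and 7]{Gri} and \cite{KO}. A partition of unity in $Y$ reduces $\Omega$ to congruent rectangles.

\subsection{The leading order of the approximate solution}
The Euler vorticity equation reads $u_e\Delta v_e=v_e\Delta u_e$. Thus $\Delta\ue=q\ue$ with $q=\Delta u_e/u_e$, and taking the divergence gives $\ue\cdot\na q=0$. The linearization of $\{\Psi,\Delta\Psi\}$ at $\psi^0$ is therefore
\begin{equation}\label{L0}
\cL_0\Theta=\dv(\ue\Delta\Theta-\Theta\Delta\ue)=\ue\cdot\na(\Delta-q)\Theta,
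\end{equation}
and we have
\begin{equation}\label{ground}
(\Delta-q)(u_eG)=u_e^{-1}\dv(u_e^2\na G).
\end{equation}

The streamline coordinates $t=X$, $s=\psi^0(X,Y)$ define a diffeomorphism of $\overline\Omega$. All derivatives of positive order of this map and of its inverse are bounded. We have $\ue\cdot\na=u_e\p_t$ and $dt\,ds=u_e\,dX\,dY$. Since $\p_X=\p_t-v_e\p_s$ and $\p_Y=u_e\p_s$,
\begin{equation}\label{A}
\begin{gathered}
\dv(u_e^2\na G)\,dX\,dY=\cA G\,dt\,ds,\\
\cA=\dv_{t,s}(A\na_{t,s}\,\cdot\,),\qquad A=u_e\begin{pmatrix}1&-v_e\\-v_e&u_e^2+v_e^2\end{pmatrix}.
\end{gathered}
\end{equation}
The matrix $A$ is as in (F1), and $\na A\to0$ uniformly as $s\to\infty$.

\subsection{The main profile of the approximate solution}
Fix an approximate solution, and let $\beta=(1+y)^{-1}$. Then $Y\beta\le\se$ and $\|\beta\|\lesssim\e^{1/4}$. By \eqref{app}, for all $i,j,M$,
\begin{equation}\label{prof1}
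\begin{aligned}
|\p_X^i\p_Y^j(U_s-u_e)|&\lesssim\se+\e^{-j/2}\beta^M,\\
|\p_X^i\p_Y^j(V_s-v_e)|&\lesssim\se+\e^{(1-j)/2}\beta^M .
\end{aligned}
\end{equation}
In particular $\Us-\ue=O(\se)$, with all derivatives, on each set $\{Y\ge\delta\}$ with $\delta>0$ fixed.

The difference $U_s-u_p$ vanishes on the wall and has a bounded $Y$-derivative, so it is $O(\se\,y)$. Use this and \eqref{HP} for bounded $y$, and use \eqref{prof1} for large $y$. We get
\begin{equation}\label{prof2}
U_s\sim\min(y,1),\qquad U_{sY}|_{Y=0}\sim\e^{-1/2}.
\end{equation}
The function $V_{sY}=-U_{sX}$ vanishes on the wall, so $|V_{sY}|\lesssim\min(y,1)$ by \eqref{prof1}. Hence
\begin{equation}\label{prof3}
Q:=V_s/U_s=O(\min(Y,1)).
\end{equation}
It follows that, for $k\ge1$,
\begin{equation}\label{prof4}
|\na V_s|+|V_s||\na U_s|+\e^{k/2}|\na^k\Us|\lesssim1,\qquad \e^{(k-1)/2}|\na^k\Us|\lesssim1+Y^{-1}.
\end{equation}
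Finally, subtracting $v_e\Delta u_e-u_e\Delta v_e=0$ and using \eqref{prof1} and \eqref{prof3}, we find
\begin{equation}\label{r}
r:=V_s\Delta U_s-U_s\Delta V_s=O(\se+\beta/Y).
\end{equation}

\section{Estimates for the limit problem}

Let $\cD$ be the set of smooth functions on $\overline\Omega$ with bounded support which vanish on $\p\Omega$ and near the two corners. Let $\cD_0=\{\Theta\in\cD:\na\Theta=0\text{ on }X=0\}$. Both sets are preserved by multiplication by $u_e^{\pm1}$ and by the change to $(t,s)$.

The set $\cD$ is dense in $H^2\cap H_0^1$. Indeed, odd reflection, mollification and truncation give smooth approximations which vanish on $\p\Omega$. These are $O(\rho^2)$ at distance $\rho$ from a corner, so cutting them off at that distance changes them by $O(\rho)$ in $H^2$.

We define
\begin{equation}\label{K}
\cK_L=\{\Xi\in H_0^1(\Omega_L):\la\cL_0\Theta,\Xi\ra=0\text{ for all }\Theta\in\cD_0\},\qquad d(L)=\dim\cK_L .
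\end{equation}

\begin{proposition}\label{limit}
The dimension $d=d(L)$ is finite. There are $g_1,\dots,g_d\in C_c^\infty(0,\infty)$ such that, with $\Theta_j=X\chi(4X/L)g_j(Y)$, the map $\Xi\mapsto(\la\cL_0\Theta_j,\Xi\ra)_{j\le d}$ is injective on $\cK_L$.
\end{proposition}

By \eqref{L0}--\eqref{A}, for $G\in\cD$ and $\Xi\in H^1_0$,
\begin{equation}\label{pair}
\la\cL_0(u_eG),\Xi\ra=-\int_\Omega\Xi_t\,\cA G\,dt\,ds .
\end{equation}
In the lemmas of this section, derivatives and norms are taken in the variables $(t,s)$, and $Z=\Xi_t$. We introduce
\[
\cT\Xi=\cA Z,\qquad \E_L=\{\Xi\in H_0^1:\ tZ\in H_0^1,\ \cT\Xi\in L^2\}.
\]
With its natural norm $\E_L$ is a Hilbert space.

\begin{lemma}\label{reg}
Every $\Xi\in\E_L$ satisfies
\begin{equation}\label{regest}
\|tZ\|_{H^1}+\|t^2Z\|_{H^2}+\|\Xi\|_{H^2}\lesssim\|\cT\Xi\|+\|\na\Xi\| .
\end{equation}
The kernel of $\cT$ in $\E_L$ is $\cK_L$.
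\end{lemma}

\begin{proof}
Call the right side $M$. We have $\cA(tZ)=t\cT\Xi+[\cA,t]Z$, and the commutator is of first order. By (F1), $\|tZ\|_{H^1}\lesssim M$. Next, $\cA(t^2Z)=t^2\cT\Xi+O(t|\na Z|+|Z|)$, so $\|t^2Z\|_{H^2}\lesssim M$.

We now use Hardy's inequality
\[
\|t^kf\|\lesssim\|t^{k+1}f_t\|+\|t^{k+1}f\|,\qquad k=0,1 .
\]
With $k=1$ and $f=\Xi_{ss}=-\int_t^LZ_{ss}$ it gives $\|t\Xi_{ss}\|\lesssim M$. Hence $\|t\na^2\Xi\|\lesssim M$. Now take $k=0$ and $f=\cA\Xi$. Since $f_t=\cT\Xi+\dv(A_t\na\Xi)$, we get $\|\cA\Xi\|\lesssim M$. Then (F1) gives \eqref{regest}.

Suppose $\Xi\in\E_L$ and $\cT\Xi=0$. Then $Z\in H^1$, and $Z$ vanishes on $s=0$ and on $t=L$. For $G\in\cD_0$ we therefore have $\int Z\cA G=-\int A\na Z\cdot\na G=0$, so $\Xi\in\cK_L$.

Conversely, let $\Xi\in\cK_L$. Then $\cA Z=0$ in distributions. If $G\in\cD$, then $tG\in\cD_0$, and so $\int tZ\,\cA G=-\int Z[\cA,t]G$. The right side is a bounded functional of $G\in H_0^1$. By (F1) it equals $\int\tilde Z\cA G$ for some $\tilde Z\in H_0^1$. Since $\cA\cD$ is dense in $L^2$, we get $tZ=\tilde Z$, and thus $\Xi\in\E_L$.
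\end{proof}

The next proof is an inviscid, adjoint version of the three multipliers of \cite{GZ2}.

\begin{lemma}\label{small}
Let $\Xi\in\E_L$ and $\mu=\sup_{\supp\Xi}(|A_t|+|\p_sA_{12}|)$. There is $c=c(c_0,C_0)>0$ such that $L\mu\le c$ implies $\|\na\Xi\|\lesssim\|\cT\Xi\|_{-1}$.
\end{lemma}

\begin{proof}
After dilating $(t,s)$ we may take $L=1$. The constants below depend only on $c_0$ and $C_0$. For $H\in H^1_0$ put $a(H)=\int A\na Z\cdot\na H$, so that $|a(H)|\le\|\cT\Xi\|_{-1}\|\na H\|$. We have $\na\Xi=0$ on $t=1$ and $\na\Xi=(Z,0)$ on $t=0$. With $\rho=t(1-t)$, integration by parts gives
\begin{align*}
a(\Xi)&=-\frac12\int_{t=0}A_{11}Z^2+O(\mu\|\na\Xi\|^2),\\
a(\rho Z)&=\int\rho A\na Z\cdot\na Z+\int A_{11}Z^2-\frac12\int_{t=0}A_{11}Z^2+O(\mu\|Z\|^2),\\
a(t\Xi)&=-\frac12\int A\na\Xi\cdot\na\Xi-\int Z(A\na\Xi)_1+O(\mu\|\na\Xi\|^2).
\end{align*}
Subtract the first identity from the second, and use $\|\na(\rho Z)\|\le\|\sqrt\rho\na Z\|+\|Z\|$. This yields
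\[
\|Z\|^2\lesssim\mu\|\na\Xi\|^2+\|\cT\Xi\|_{-1}\|\na\Xi\|+\|\cT\Xi\|_{-1}^2 .
\]
By the third identity $\|\na\Xi\|^2$ obeys the same bound. The claim follows for small $\mu$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{limit}.}
For large $R$, Lemma \ref{small} applies to $\eta_R(s)\Xi$. Moreover
\[
\|\cT(\eta_R\Xi)\|_{-1}=\|\eta_R\cT\Xi+[\cA,\eta_R]Z\|_{-1}\lesssim\|\cT\Xi\|+\|Z\|_{L^2(s<2R)} .
\]
Together with \eqref{regest}, this gives
\[
\|\Xi\|_{\E_L}\lesssim\|\cT\Xi\|+\|\Xi\|_{H^1(s<2R)} .
\]
The restriction map $\E_L\to H^1(s<2R)$ is compact by \eqref{regest}. Therefore
\begin{equation}\label{semiF}
\cT:\E_L\to L^2\ \text{ has finite-dimensional kernel and closed range.}
\end{equation}
In particular $d<\infty$.

For $g\in C_c^\infty(0,\infty)$ let $\Theta_g=X\chi(4X/L)g(Y)$. Every $\Theta\in\cD$ differs from some $\Theta_g$ by an element of $\cD_0$. Suppose that $\Xi\in\cK_L$ and $\la\cL_0\Theta_g,\Xi\ra=0$ for all $g$. Then \eqref{pair} vanishes for all $G\in\cD$. Hence $\Xi_t=0$, and so $\Xi=0$. The functionals $\la\cL_0\Theta_g,\cdot\ra$ thus span the dual of $\cK_L$, and we choose a basis among them.\qed

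\medskip
To vary $L$ we will need the following analyticity property.

\begin{lemma}\label{analytic}
Let \eqref{Euler} and \eqref{HE} hold in $\Omega_{L_0}$, and let $\gamma\in C_c^\infty(0,L_0)$. Then $A^\tau(t,s)=A(t+\tau\gamma(t),s)$ is a real analytic function of small $\tau$ with values in $W^{1,\infty}(\Omega_{L_0})$.
\end{lemma}

\begin{proof}
Write $Y=\cY(t,s)$, so that $\na\cY=(v_e/u_e,1/u_e)$. Let $\Gamma(p)=(1+p_1^2)/(2p_2)$. A direct computation gives
\[
\Gamma'(\na\cY)=(v_e,-\tfrac12|\ue|^2),\qquad\Gamma''(\na\cY)=A,\qquad \dv\Gamma'(\na\cY)=v_{eX}-u_{eY}.
\]
The vorticity $v_{eX}-u_{eY}$ is a function $F(s)$ of $s$ alone. Let $\mathcal O\subset\Omega_{L_0}$ be a smooth domain obtained by rounding the two corners away from $\supp\gamma\times[0,\infty)$. Put $\na_\tau=((1+\tau\gamma')^{-1}\p_t,\p_s)$. The function $h^\tau=\cY(t+\tau\gamma(t),s)-\cY(t,s)$ solves
\begin{equation}\label{ift}
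\na_\tau\cdot\Gamma'(\na_\tau(\cY+h))-F(s)=0\ \text{ in }\mathcal O,\qquad h|_{\p\mathcal O}=0 .
\end{equation}
It tends to $0$ in $C^{2,1/2}(\overline{\mathcal O})$ as $\tau\to0$. Here the H\"older norms are uniform on $\mathcal O$.

Since $\Gamma$ is rational and $\cY_s\ge1/C_0$, the left side of \eqref{ift} is a real analytic map of small $(\tau,h)$ into $C^{0,1/2}(\overline{\mathcal O})$. Its derivative in $h$ at $(0,0)$ is $\cA$. For large $\Lambda$, the positive bounded function $b=2e^{\Lambda L_0}-e^{\Lambda t}$ satisfies $\cA b\le-1$. For small $\nu>0$ we also have $\cA(be^{\nu s})<0$. The maximum principle with these barriers, exhaustion by bounded domains and Schauder estimates show that $\cA$, with zero boundary values, is an isomorphism $C^{2,1/2}\to C^{0,1/2}$.

By the analytic implicit function theorem, $h^\tau$ is analytic in $\tau$. Hence so is $A^\tau=\Gamma''(\na_\tau(\cY+h^\tau))$ on $\mathcal O$. For $t\notin\supp\gamma$ we have $A^\tau=A$.
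\end{proof}

\section{Estimates of the remainder}

We return to the variables $(X,Y)$. For a remainder with stream-function $\Phi$,
\begin{equation}\label{rem}
\begin{gathered}
\cN(\Psi_s+\Phi)=\cN(\Psi_s)+\cL\Phi+\{\Phi,\Delta\Phi\},\\
\cL\Phi=\dv(\Us\Delta\Phi-\Phi\Delta\Us)-\e\Delta^2\Phi .
\end{gathered}
\end{equation}
Let $\|\Phi\|_\Z=\|\Phi\|_{H^1}+\e^{1/2}\|\Phi\|_{H^2}+\e^{3/2}\|\Phi\|_{H^3}$. The goal of this section is the following.

\begin{proposition}\label{linear}
For small $\e$ there is a linear map $f\mapsto(\Phi,c)$ from $H^{-1}$ to $(H^3\cap H_0^2)\times\R^d$ such that
\[
\cL\Big(\Phi+\sum_{j=1}^dc_j\Theta_j\Big)=f,\qquad \|\Phi\|_\Z+|c|\lesssim\|f\|_{-1}.
\]
\end{proposition}

The adjoint of $\cL:H^2_0\to H^{-2}$ is
\[
\cL^*\Xi=-\Delta(\Us\cdot\na\Xi+\e\Delta\Xi)+\Delta\Us\cdot\na\Xi .
\]
For $\Phi,\Xi\in H^2$ we put
\[
B(\Phi,\Xi)=\int(\Us\Delta\Phi-\Phi\Delta\Us)\cdot\na\Xi+\e\int\na^2\Phi:\na^2\Xi .
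\]
On $H_0^2\times H_0^2$ this equals $-\la\cL\Phi,\Xi\ra=-\la\cL^*\Xi,\Phi\ra$. Since $\Us$ is divergence-free, every $\Phi\in H_0^2$ satisfies
\begin{equation}\label{energy}
\la\Us\cdot\na\Phi,\Delta\Phi\ra=-\sum_i\la\p_i\Us\cdot\na\Phi,\p_i\Phi\ra,\qquad \la\Delta\Us\cdot\na\Phi,\Phi\ra=0 .
\end{equation}

For quotients we use the space and the norm
\[
\cG=\{G\in H^2\cap H_0^1:G_X=0\text{ on }X=0,L\},\qquad \|G\|_*^2=\|\na G\|^2+\e\|\sqrt{U_s}\na^2G\|^2 .
\]
If $G\in\cG$, then $\Phi=U_sG\in H_0^2$ and
\begin{equation}\label{quot}
\Us\Delta\Phi-\Phi\Delta\Us=\dv(U_s^2\na G)\,[1,Q]+[0,rG].
\end{equation}
Also, by \eqref{prof4} and Hardy's inequality,
\begin{equation}\label{UG}
\|\na(U_sG)\|\lesssim\|\na G\|,\qquad\se\|\na^2(U_sG)\|\lesssim\|G\|_* .
\end{equation}

The first lemma is taken from \cite{GZ1}.

\begin{lemma}\label{Hardy}
For $H\in H^1(0,\infty)$, uniformly in $X$ and in $0<\xi\le1$,
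\[
\|H\|_{L^2_Y}^2\lesssim\xi\e\|\sqrt{U_s}H_Y\|_{L^2_Y}^2+\xi^{-2}\|U_sH\|_{L^2_Y}^2 .
\]
\end{lemma}

\begin{proof}
Let $\tilde\chi=\chi(y/\xi)$. Integration by parts gives $\|\tilde\chi H\|_{L^2_Y}\le2\|Y(\tilde\chi H)_Y\|_{L^2_Y}$. It remains to note that $Y^2\tilde\chi^2\lesssim\xi\e U_s$ and $|Y\tilde\chi_Y|+|1-\tilde\chi|\lesssim U_s/\xi$, by \eqref{prof2}.
\end{proof}

Using \eqref{prof3}, fix $\delta>0$, independent of $\e$, such that $|Q|\le1/2$ for $Y\le2\delta$. The next lemma controls the layer on an interval of any length.

\begin{lemma}\label{weighted}
There are $\lambda,c,C>0$, independent of small $\e$, such that with $\omega=e^{-\lambda X}$ every $G\in\cG$ satisfies
\[
J(G):=B(U_sG,\omega G)+\e\int_{Y=0}\omega U_{sY}G_Y^2\ \ge\ c\|G\|_*^2-C\|G\|^2-C\|\Us\cdot\na G\|_{L^2(Y>2\delta)}^2 .
\]
\end{lemma}

\begin{proof}
Write $\|f\|_\omega=\|\sqrt\omega f\|$. Let $\mathcal E$ denote any quantity such that
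\[
|\mathcal E|\le C_1\|\na G\|_\omega^2+C_\lambda\big(\|G\|\|\na G\|+\se\|G\|_*^2\big),
\]
where $C_1$ does not depend on $\lambda$. Note that $\na G=0$ on $X=0,L$, and that $U_s=G=G_X=0$ on the wall.

By \eqref{quot}, the inviscid part of $B(U_sG,\omega G)$ is
\[
\int\dv(U_s^2\na G)\,\mathbf b\cdot\na G-\lambda\int\dv(U_s^2\na G)\,\omega G+\int\omega rGG_Y,\qquad \mathbf b=\omega[1,Q].
\]
The third term is $\mathcal E$, by \eqref{r} and Hardy's inequality at each fixed $X$. The second term is
\[
\lambda\|U_s\na G\|_\omega^2-\lambda^2\int\omega U_s^2GG_X=\lambda\|U_s\na G\|_\omega^2+\mathcal E .
\]
Integration by parts turns the first term into
\[
\frac12\int\dv(U_s^2\mathbf b)|\na G|^2-\sum_{i,j}\int U_s^2\,\p_ib_j\,\p_iG\,\p_jG,
\]
with no boundary terms. Here $\dv(U_s^2\mathbf b)=\omega(-\lambda U_s^2+\Us\cdot\na U_s)$. Both $\Us\cdot\na U_s$ and $U_s^2\na Q=U_s\na V_s-V_s\na U_s$ are bounded, by \eqref{prof4}. So the first term equals
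\[
-\frac\lambda2\|U_s\na G\|_\omega^2+\lambda\int\omega U_s^2G_X(G_X+QG_Y)+\mathcal E ,
\]
and the whole inviscid part equals
\begin{equation}\label{inv}
\lambda\int\omega U_s^2\Big(\frac12|\na G|^2+G_X(G_X+QG_Y)\Big)+\mathcal E .
\end{equation}
For $Y\le2\delta$ the bracket is at least $\frac14|\na G|^2$. For $Y>2\delta$ it is at least $\frac14|\na G|^2-(G_X+QG_Y)^2$.

In the viscous part, the terms in which a derivative falls on $\omega$ are bounded by $C_\lambda\e\|\na^2(U_sG)\|\|\na G\|$. They are $\mathcal E$ by \eqref{UG}. The remaining terms are
\[
\e\int\omega\Big(U_s|\na^2G|^2+\na U_s\cdot\na|\na G|^2+G\,\na^2U_s:\na^2G\Big).
\]
We integrate the last two by parts:
\begin{align*}
\e\int\omega\na U_s\cdot\na|\na G|^2&=-\e\int_{Y=0}\omega U_{sY}G_Y^2-\e\int\omega(\Delta U_s-\lambda U_{sX})|\na G|^2,\\
\e\int\omega G\,\na^2U_s:\na^2G&=-\e\int\omega\,(\na^2U_s\na G)\cdot\na G-\e\int\omega G\,\na(\Delta U_s-\lambda U_{sX})\cdot\na G .
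\end{align*}
By \eqref{prof4}, $\e|\na^2U_s|\lesssim1$ and $\e|\na^3U_s|\lesssim1+1/Y$. So the three integrals over $\Omega$ on the right are $\mathcal E$. Adding \eqref{inv}, we obtain
\[
J(G)\ge\frac\lambda4\|U_s\na G\|_\omega^2+\e\|\sqrt{U_s}\na^2G\|_\omega^2-\lambda\|\Us\cdot\na G\|_{L^2(Y>2\delta)}^2-|\mathcal E| .
\]

Apply Lemma \ref{Hardy} to $\na G$ at each $X$, multiply by $\omega$ and integrate. Choosing first $\xi$ small and then $\lambda$ large, we get
\[
(C_1+1)\|\na G\|_\omega^2\le\frac\lambda4\|U_s\na G\|_\omega^2+\frac\e2\|\sqrt{U_s}\na^2G\|_\omega^2 .
\]
Now $\lambda$ is fixed and $\omega\ge e^{-\lambda L}$. The terms containing $C_\lambda$ are handled by Young's inequality and the smallness of $\e$.
\end{proof}

For the adjoint operator we now reduce the two negative terms in Lemma \ref{weighted} to a compact one.

\begin{lemma}\label{garding}
There is $R_0$, independent of small $\e$, such that every $\Xi\in H_0^2$ with $\cL^*\Xi\in H^{-1}$ satisfies
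\[
\|\Xi\|_*\lesssim\|\cL^*\Xi\|_{-1}+\|\Xi\|_{L^2(Y<R_0)} .
\]
\end{lemma}

\begin{proof}
Take $G=\Xi/\omega\in H_0^2$ in Lemma \ref{weighted}. Then $J(G)=-\la\cL^*\Xi,U_sG\ra$, and \eqref{UG} gives
\begin{equation}\label{g1}
\|\Xi\|_*\lesssim\|\cL^*\Xi\|_{-1}+\|\Xi\|+\|\Us\cdot\na\Xi\|_{L^2(Y>2\delta)} .
\end{equation}

\emph{Step 1: localization.} For $R\ge\delta$ set
\begin{gather*}
\Xi_R=\eta_R(Y)\Xi,\qquad W=\Us\cdot\na\Xi_R,\qquad D=\se\|\na^2\Xi_R\|=\se\|\Delta\Xi_R\|,\\
\mu_R=R^{-1}+\sup_{Y\ge R}(|\na\Us|+|\na^2\Us|),\qquad m=\|\cL^*\Xi\|_{-1}+\mu_R\|\Xi\|_* .
\end{gather*}
The constants below do not depend on $R$. We have $\mu_R\lesssim1$ and $D+\|W\|\lesssim\|\Xi\|_*$. With $w=\Us\cdot\na\Xi+\e\Delta\Xi$,
\begin{gather*}
W+\e\Delta\Xi_R=\eta_Rw+z,\qquad z=V_s\eta_R'\Xi+\e(2\eta_R'\Xi_Y+\eta_R''\Xi),\\
\Delta(\eta_Rw)=\eta_R(\Delta\Us\cdot\na\Xi-\cL^*\Xi)+2\p_Y(\eta_R'w)-\eta_R''w .
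\end{gather*}
Since $\|\na z\|\lesssim R^{-1}\|\Xi\|_*$ and $\|w\|_{L^2(Y>\delta)}\lesssim\|\Xi\|_*$, it follows that
\begin{equation}\label{g2}
|\la W+\e\Delta\Xi_R,\Delta\Phi\ra|\lesssim m\|\na\Phi\|\qquad\text{for all }\Phi\in H_0^2 .
\end{equation}
Taking $\Phi=\Xi_R$ and using \eqref{energy}, we get
\begin{equation}\label{g3}
D^2\lesssim m\|\Xi\|_* .
\end{equation}

\emph{Step 2: the derivative along the flow.} Let $H\in H^2\cap H_0^1$ solve $\Delta H=W=\dv(\Us\Xi_R)$. Then $\|H\|_{H^2}\lesssim\|W\|$ and $\|\na H\|\lesssim\|\Xi_R\|$. Let $\vartheta=\chi(X/\e)+\chi((L-X)/\e)$. It is supported in the set $S$ of points within $2\e$ of the lateral sides. The Poincar\'e and trace inequalities in $X$ give
\[
\e^{-1}\|H\|_{L^2(S)}\lesssim\|H_X\|_{L^2(S)}\lesssim\se\,\|\Xi_R\|^{1/2}\|W\|^{1/2}.
\]
Consequently $\Phi=\eta_{\delta/2}(Y)(1-\vartheta)H$ lies in $H_0^2$, with $\|\na\Phi\|\lesssim\|\na H\|\lesssim\|\Xi_R\|$, and
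\[
\|\Delta(\vartheta H)\|\lesssim\|W\|+\e^{-1/2}\|\Xi_R\|^{1/2}\|W\|^{1/2}.
\]
On the support of $\Xi_R$ we have $\Delta\Phi=W-\Delta(\vartheta H)$. Since $\na\Xi_R$ vanishes on the lateral sides, we also have $\|W\|_{L^2(S)}+\e\|\Delta\Xi_R\|\lesssim\se D$. Thus \eqref{g2} yields
\begin{equation}\label{g4}
\|W\|^2\lesssim m\|\Xi_R\|+\se D\|W\|+D\|\Xi_R\|^{1/2}\|W\|^{1/2}.
\end{equation}

For $R=\delta$ we have $W=\Us\cdot\na\Xi$ on $Y>2\delta$, and \eqref{g4} gives
\[
\|W\|^2\lesssim(\|\cL^*\Xi\|_{-1}+\|\Xi\|_*)\|\Xi\|+\se\|\Xi\|_*^2+\|\Xi\|_*^{3/2}\|\Xi\|^{1/2}.
\]
By \eqref{g1} and Young's inequality,
\begin{equation}\label{g5}
\|\Xi\|_*\lesssim\|\cL^*\Xi\|_{-1}+\|\Xi\| .
\end{equation}

\emph{Step 3: the far field.} The identity $\int U_s\Xi_R^2=-2\int X\Xi_RW$ shows that $\|\Xi_R\|\lesssim\|W\|$. Hence \eqref{g4} and \eqref{g3} imply
\[
\|\Xi_R\|\lesssim\|W\|\lesssim m+D\lesssim m+m^{1/2}\|\Xi\|_*^{1/2}.
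\]
By \eqref{HE} and \eqref{prof1}, $\mu_R$ is as small as we wish once $R$ is large and $\e$ is small. Insert $\|\Xi\|\le\|\Xi_R\|+\|\Xi\|_{L^2(Y<2R)}$ in \eqref{g5} and absorb the terms containing $\|\Xi\|_*$. This proves the lemma with $R_0=2R$.
\end{proof}

To pass to the limit we adapt the test functions to the wall layer and to a layer of width $\e$ at the outflow.

\begin{lemma}\label{test}
For every $\Theta\in\cD_0$ there are $\Theta^\e\in H_0^2$, bounded in $H^1$, such that $\cL\Theta^\e\to\cL_0\Theta$ in $H^{-1}$ as $\e\to0$. Moreover $\cL\Theta_j\to\cL_0\Theta_j$ in $H^{-1}$.
\end{lemma}

\begin{proof}
If $\Theta\in\cD$ vanishes near the wall, then $\cL\Theta\to\cL_0\Theta$ in $H^{-1}$ by \eqref{prof1}. This proves the last statement. A function in $\cD_0$ vanishes near the corners, so a cut-off in $Y$ reduces the first statement to two cases.

\emph{Case 1: $\Theta$ vanishes near the lateral sides.} Put $G=\Theta/u_e$ and $\Theta^\e=U_sG$. This is bounded in $H^1$ by \eqref{UG}. By \eqref{quot}, $\cL\Theta^\e$ is the divergence of
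\[
\p_X(U_s^2\na G)+[0,\ U_sV_s\Delta G+2V_s\na U_s\cdot\na G+rG]-\e\na\Delta(U_sG).
\]
Likewise $\cL_0\Theta$ is the divergence of the field obtained by replacing $\Us,r,\e$ with $\ue,0,0$. Since $|G|\lesssim Y$, the bounds \eqref{prof1}, \eqref{prof3} and \eqref{r} show that the two fields differ by $O(\se+\beta)$. They are supported in a fixed bounded set, so the difference is $O(\e^{1/4})$ in $L^2$.

\emph{Case 2: $\Theta$ vanishes near the wall.} Put $g=\Theta_X(L,\cdot)$, $a=U_s(L,\cdot)$, $\zeta=\chi(4(L-X)/L)$ and
\[
E=\e\zeta\,\frac ga\,e^{-a(L-X)/\e},\qquad\Theta^\e=\Theta+\e\zeta\frac ga-E .
\]
Then $\Theta^\e\in H_0^2$ is bounded in $H^1$, and $\cL(\Theta+\e\zeta g/a)\to\cL_0\Theta$. On $\supp g$ we have $a\ge c_0/2$. Let $\varrho=e^{-c_0(L-X)/(4\e)}\mathbf 1_{\supp g}(Y)$, so that $\|\varrho\|\lesssim\se$. Then
\[
|\p_X^i\p_Y^jE|\lesssim\e^{1-i}\varrho,\qquad U_sE_{XX}-\e E_{XXX}=(U_s-a)E_{XX}+O(\varrho)=O(\varrho),
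\]
because $|U_s-a|\lesssim L-X$. Therefore
\[
\Us\Delta E-E\Delta\Us-\e\na\Delta E=[0,\p_X(V_sE_X)]+O(\varrho).
\]
The divergence of the first field on the right is the $X$-derivative of $\p_Y(V_sE_X)=O(\varrho)$. Hence $\|\cL E\|_{-1}\lesssim\se$.
\end{proof}

The last lemma recovers higher derivatives from the first ones.

\begin{lemma}\label{higher}
Let $\Phi\in H_0^2$ and $\cL\Phi\in H^{-1}$. Then $\Phi\in H^3$, $G=\Phi/U_s\in\cG$, and
\begin{gather}
-\la\cL\Phi,\Xi\ra=B(\Phi,\Xi)+2\e\int_{Y=0}U_{sY}G_Y\Xi_Y\qquad\text{for all }\Xi\in\cG,\label{green}\\
\|\Phi\|_\Z+\|G\|_*+\e^{1/4}\|G_Y\|_{L^2(Y=0)}\lesssim\|\cL\Phi\|_{-1}+\|\na\Phi\| .\label{high}
\end{gather}
\end{lemma}

\begin{proof}
By (F2), \eqref{rem} and \eqref{prof4}, we have $\Phi\in H^3$ and
\begin{equation}\label{H3}
\e\|\Phi\|_{H^3}\lesssim\|\cL\Phi\|_{-1}+\|\Phi\|_{H^2}+\e^{-1/2}\|\na\Phi\| .
\end{equation}
By Minkowski's inequality, $\Phi/Y=\int_0^1\Phi_Y(X,\theta Y)\,d\theta$ lies in $H^2$. On the wall it vanishes and its $Y$-derivative is $\frac12\Phi_{YY}$. The function $Y/U_s$ is smooth up to the wall. Hence $G\in\cG$, and $\Phi_{YY}=2U_{sY}G_Y$ on $Y=0$. Now \eqref{green} follows from Green's formula
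\[
\la\Delta^2\Phi,\Xi\ra=\int\na^2\Phi:\na^2\Xi+\int_{Y=0}\Phi_{YY}\Xi_Y\qquad(\Xi\in\cG).
\]

For $\Xi=\omega G$ the right side of \eqref{green} is $J(G)+\e\int_{Y=0}\omega U_{sY}G_Y^2$. Lemma \ref{weighted} and \eqref{prof2} give
\[
\|G\|_*^2+\se\|G_Y\|_{L^2(Y=0)}^2\lesssim\|\cL\Phi\|_{-1}\|\na G\|+\|G\|^2+\|\na G\|_{L^2(Y>2\delta)}^2 .
\]
Since $|G|\lesssim|\Phi|(1+1/Y)$, the last two terms are $O(\|\na\Phi\|^2)$. Together with \eqref{UG} and \eqref{H3}, this proves \eqref{high}.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{linear}.}
Let $\mathcal X=\{\Xi\in H_0^2:\cL^*\Xi\in H^{-1}\}$. We claim that, for small $\e$,
\begin{equation}\label{adj}
\|\Xi\|_*\lesssim\|\cL^*\Xi\|_{-1}+\sum_{j=1}^d|\la\cL\Theta_j,\Xi\ra|\qquad(\Xi\in\mathcal X).
\end{equation}
Otherwise there are $\e_n\to0$ and $\Xi_n$ with $\|\Xi_n\|_*=1$ for which the right side tends to $0$. After passing to a subsequence, $\Xi_n\rightharpoonup\Xi$ in $H_0^1$. For $\Theta\in\cD_0$, Lemma \ref{test} gives
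\[
\la\cL_0\Theta,\Xi\ra=\lim\la\cL\Theta^{\e_n},\Xi_n\ra=\lim\la\cL^*\Xi_n,\Theta^{\e_n}\ra=0 ,
\]
so $\Xi\in\cK_L$. Also $\la\cL_0\Theta_j,\Xi\ra=\lim\la\cL\Theta_j,\Xi_n\ra=0$. By Proposition \ref{limit}, $\Xi=0$. Rellich's theorem then gives $\|\Xi_n\|_{L^2(Y<R_0)}\to0$, which contradicts Lemma \ref{garding}.

Let $f\in H^{-1}$. By \eqref{adj}, the rule $(\cL^*\Xi,(\la\cL\Theta_j,\Xi\ra)_j)\mapsto\la f,\Xi\ra$ defines a functional of norm $O(\|f\|_{-1})$ on a subspace of $H^{-1}\times\R^d$. Extend it by continuity, and by zero on the orthogonal complement. We obtain $(\Phi,c)\in H_0^1\times\R^d$, linear in $f$, with $\|\na\Phi\|+|c|\lesssim\|f\|_{-1}$ and
\[
\la\cL^*\Xi,\Phi\ra=\la f',\Xi\ra\quad(\Xi\in\mathcal X),\qquad f'=f-\sum_jc_j\cL\Theta_j .
\]

It remains to show that $\Phi\in H_0^2$. By \eqref{energy} and interpolation, $B+\Lambda\la\cdot,\cdot\ra$ is coercive on $H_0^2$ for some $\Lambda=\Lambda(\e)$. So $\Lambda-\cL$ and $\Lambda-\cL^*$ are isomorphisms $H_0^2\to H^{-2}$. Let $\tilde\Phi=(\Lambda-\cL)^{-1}(\Lambda\Phi-f')$. Then $\la(\Lambda-\cL^*)\Xi,\tilde\Phi-\Phi\ra=0$ for all $\Xi\in\mathcal X$, and $(\Lambda-\cL^*)\mathcal X=H^{-1}$. Hence $\Phi=\tilde\Phi\in H_0^2$ and $\cL\Phi=f'$. Since $\|f'\|_{-1}\lesssim\|f\|_{-1}$, Lemma \ref{higher} completes the proof.\qed

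\section{Proof of the main theorems}

\noindent\textbf{Proof of Theorem \ref{main}.}
Approximate solutions exist by Proposition \ref{construct}. Take $d$ and $g_j$ from Proposition \ref{limit}. Write $\mathcal Rf=\Phi+\sum c_j\Theta_j$ for the solution given by Proposition \ref{linear}, so that $\|\mathcal Rf\|_\Z\lesssim\|f\|_{-1}$. By \eqref{rem}, it suffices to find a fixed point in $H^3$ of
\[
\Phi\longmapsto-\mathcal R\big(\cN(\Psi_s)+\{\Phi,\Delta\Phi\}\big).
\]
Agmon's inequality gives
\begin{equation}\label{agmon}
\|\na\Phi\|_{L^\infty}\lesssim\|\Phi\|_{H^1}^{1/2}\|\Phi\|_{H^3}^{1/2}\le\e^{-3/4}\|\Phi\|_\Z .
\end{equation}
Since $\{\Phi,\Delta\Phi'\}=\dv([\Phi_Y,-\Phi_X]\Delta\Phi')$, we get
\[
\|\{\Phi,\Delta\Phi'\}\|_{-1}\le\|\na\Phi\|_{L^\infty}\|\Delta\Phi'\|\lesssim\e^{-5/4}\|\Phi\|_\Z\|\Phi'\|_\Z .
\]
Choose $K$ with $\|\mathcal R\cN(\Psi_s)\|_\Z\le K\e^\sigma$. On the ball $\|\Phi\|_\Z\le2K\e^\sigma$ the map has Lipschitz constant $O(\e^{\sigma-5/4})$. For small $\e$ it is therefore a contraction of this ball into itself.

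Let $\Phi$ be the fixed point and put $\U^\e=\Us+[\Phi_Y,-\Phi_X]$. Then $\U^\e$ solves \eqref{NS}. We have $\Phi-\sum c_j^\e\Theta_j\in H_0^2$ with $|c^\e|\lesssim\e^\sigma$, which gives \eqref{BC}. Finally \eqref{conv} follows from \eqref{agmon} and \eqref{app}, because $\sigma-3/4>1/2$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{main2}.}
(i) We have $\p_t=\p_X+(v_e/u_e)\p_Y$, $\p_s=u_e^{-1}\p_Y$ and $u_{eX}=-v_{eY}$. Hence
\[
|A_t|+|\p_sA_{12}|\le C(c_0,C_0)\,(|\na v_e|+|v_eu_{eY}|).
\]
Now apply Lemmas \ref{reg} and \ref{small}.

\smallskip
(ii) Fix $L\in(0,L_0)$ and $\gamma\in C_c^\infty(0,L_0)$ with $\gamma(L)=1$. For small $\tau$, the map $t\mapsto t+\tau\gamma(t)$ takes $[0,L]$ onto $[0,L+\tau]$ and is the identity near $t=0$. By \eqref{regest}, $\Xi_t$ is in $H^2$ away from $t=0$ for $\Xi$ in $\E_L$ or $\E_{L+\tau}$. So composition with this map identifies $\E_{L+\tau}$ with $\E_L$. In the notation of Lemma \ref{analytic}, it turns $\cT$ into
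\[
\cT_\tau\Xi=\na_\tau\cdot\Big(A^\tau\na_\tau\frac{\Xi_t}{1+\tau\gamma'}\Big).
\]
The difference $\cT_\tau-\cT$ is a second-order operator acting on $\Xi_t$. Its coefficients vanish near $t=0$, and they are analytic in $\tau$ with values in $L^\infty$ by Lemma \ref{analytic}. Thus $\cT_\tau:\E_L\to L^2$ is an analytic family of bounded operators, and $\dim\ker\cT_\tau=d(L+\tau)$.

By \eqref{semiF} the range of $\cT$ is closed. Let $\Pi$ be the orthogonal projection onto it. For small $\tau$, the operator $\Pi\cT_\tau$ is an isomorphism from $\cK_L^\perp\subset\E_L$ onto this range. Hence $\ker\Pi\cT_\tau=(I+S_\tau)\cK_L$, where $S_\tau:\cK_L\to\cK_L^\perp$ is analytic in $\tau$. Let $M_\tau=\cT_\tau(I+S_\tau):\cK_L\to L^2$. Then $L+\tau\in\Sigma$ exactly when $\det(M_\tau^*M_\tau)=0$, where the determinant is $1$ if $\cK_L=\{0\}$.

So $\Sigma$ is locally the zero set of a real analytic function. Its set of accumulation points in $(0,L_0)$ is therefore both open and closed. By (i), $\Sigma$ contains no small $L$. Hence there is no accumulation point in $[0,L_0)$.

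\smallskip
(iii) In terms of the stream-function $\Phi\in H^3\cap H^2_0$, the linear system is $\cL\Phi=\p_YF_1-\p_XF_2$. Every $f\in H^{-1}$ is of this form with $\|\mathbf F\|=\|f\|_{-1}$. For fixed $\e$ we have $\na\Us\to0$ as $Y\to\infty$. By \eqref{energy}, $B$ is therefore coercive on $H_0^2$ up to a compact form, and $\cL:H_0^2\to H^{-2}$ is Fredholm of index zero.

If $d(L)=0$, then $\cL^*$ is injective by \eqref{adj}, and hence so is $\cL$. Thus \eqref{unif} follows from Proposition \ref{linear}.

Conversely, assume \eqref{unif} and let $\Xi\in\cK_L$. Then $\cL$ is injective, hence onto. So there are $\Phi^\e\in H_0^2$, bounded in $H^1$, with $\cL\Phi^\e=\Xi$. The right side of \eqref{high} is bounded for these functions. Along a sequence $\e\to0$ we thus have $G^\e=\Phi^\e/U_s\rightharpoonup G$ in $H_0^1$.

Let $\Theta\in\cD$ vanish near $X=L$. Put $g=\Theta_X(0,\cdot)$, $a=U_s(0,\cdot)$ and
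\[
H=\e\chi(4X/L)\,\frac ga\,(e^{-aX/\e}-1).
\]
Then $\Theta+H\in\cG$, and we use it as the test function in \eqref{green}. The function $H$ has bounded support away from the wall, and it satisfies $\|H\|_{H^1}\lesssim\se$ and $\Us\cdot\na H+\e\Delta H=O(\e)$. By \eqref{high},
\[
B(\Phi^\e,H)=\la\Delta\Phi^\e,\Us\cdot\na H+\e\Delta H\ra-\la\Phi^\e,\Delta\Us\cdot\na H\ra=O(\se).
\]
Again by \eqref{high}, the wall term in \eqref{green} is $O(\e^{1/4})$, and the viscous part of $B(\Phi^\e,\Theta)$ is $O(\se)$. By \eqref{quot}, the inviscid part of $B(\Phi^\e,\Theta)$ is
\[
-\int\na G^\e\cdot U_s^2\na(\Theta_X+Q\Theta_Y)+\int rG^\e\Theta_Y .
\]
The last integral is $O(\e^{1/4})$, by \eqref{r} and Hardy's inequality. By \eqref{prof1} and \eqref{prof3}, the field $U_s^2\na(\Theta_X+Q\Theta_Y)$ differs from $u_e^2\na\Theta_t$ by $O(\se+\beta)$. In the limit we obtain
\begin{equation}\label{conv2}
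\la\Xi,\Theta\ra=\int A\na_{t,s}G\cdot\na_{t,s}\Theta_t\,dt\,ds .
\end{equation}

By Lemma \ref{reg}, $\Xi\in H^2\cap H_0^1$ and $\na\Xi=0$ on $X=L$. Extend $\Xi$ by zero to $X>L$, compress it slightly in $X$, and use the density of $\cD$ and a cut-off in $X$. This shows that $\Xi$ is an $H^2$-limit of functions $\Theta$ as above. So \eqref{conv2} holds for $\Theta=\Xi$. Its right side then vanishes, because $\cA\Xi_t=0$ and $G\in H_0^1$. Hence $\Xi=0$, and $d(L)=0$.\qed

\appendix
\section{The high-order approximate solutions}

The scheme is the usual matched expansion, as in \cite{GI,GZ1,GZ2}. We solve each linear problem on a slightly longer interval and then restrict. In this way no compatibility condition at the corners has to be checked.

\begin{lemma}\label{outer}
For $f\in H^\infty$ and $b\in C^\infty[0,L]$ there is $\psi\in H^\infty$ with $\cL_0\psi=f$ and $\psi(X,0)=b$.
\end{lemma}

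\begin{proof}
Integrating $f/u_e$ in $t$ gives $k\in H^\infty$ with $\ue\cdot\na k=f$. By \eqref{L0} and \eqref{ground} we may take $\psi=u_eG$, where $\dv(u_e^2\na G)=u_ek$ and $G=b/u_e$ on the wall. Extend $u_e$, $k$ and $b$ to a slightly wider half-strip, with the same regularity and with $u_e\ge c_0/2$. Subtract $b\chi(Y)/u_e$ from $G$, and solve the resulting problem in $H_0^1$ of the wider half-strip. Regularity in the interior and along the flat wall gives $G\in H^\infty(\Omega)$.
\end{proof}

The linearized Prandtl operator, acting on stream-functions, is
\[
\cP\varphi=u_p\varphi_{xy}+u_{px}\varphi_y+v_p\varphi_{yy}-u_{py}\varphi_x-\varphi_{yyy}.
\]

\begin{lemma}\label{inner}
For $h\in\cS$ and $b\in C^\infty[0,L]$ there is a smooth $\varphi$ with $\cP\varphi=h$, $\varphi(x,0)=0$, $\varphi_y(x,0)=b$ and $\varphi_y\in\cS$.
\end{lemma}

\begin{proof}
Subtracting $b(x)y\chi(y)$, we may assume $b=0$. Write $u,v$ for $u_p,v_p$. We use the linearized von Mises unknown $w=u^2(\varphi/u)_y$. We have $\varphi_{yy}=w_y/u+u_{yy}\varphi/u$, and \eqref{Prandtl} gives $uu_{xy}+vu_{yy}-u_{yyy}=0$. With these two identities, $\cP\varphi=h$ becomes
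\begin{equation}\label{w}
w_x-\Big(\frac{w_y}u\Big)_y+\frac vu\,w_y-\frac{u_{yy}}{u^2}\,w=h .
\end{equation}

Extend $u$ to $-\ell\le x\le L$ for some small $\ell>0$, keeping $u(x,0)=0$ and \eqref{HP}, and put $v=-\int_0^yu_x$. The extension need not solve \eqref{Prandtl}. Extend $h$ so that it vanishes near $x=-\ell$. With $m=\min(y,1)$ we have $u\sim m$ and, for all $k$,
\[
|\p_x^k(1/u)|\lesssim m^{-1},\quad|\p_x^k(v/u)|\lesssim y,\quad|\p_y(v/u)|\lesssim1,\quad|\p_x^k(u_{yy}/u^2)|\lesssim m^{-2}.
\]
If $w(0)=0$, then $w(y)^2\le y^2\int_0^1w_y^2/m$ for $y\le1$. Hence, for $\rho=(1+y)^M$ and any $\theta>0$,
\begin{equation}\label{form}
\int\rho^2\frac{w^2}{m^2}\,dy\le\theta\int\rho^2\frac{w_y^2}m\,dy+C_\theta\int\rho^2w^2\,dy .
\end{equation}

First solve \eqref{w} on $0<y<n$, with $w=0$ at $y=0,n$ and at $x=-\ell$. By \eqref{form}, the spatial form is bounded, and coercive up to a multiple of the $L^2$ norm, in the norm $\|w_y/\sqrt m\|_{L^2(0,n)}$. It depends smoothly on $x$, and $h$ vanishes near $x=-\ell$. So Galerkin's method gives a solution which is smooth in $x$ with values in this form domain. Multiply \eqref{w} by $\rho^2w$, integrate the drift term by parts and use \eqref{form}. Uniformly in $n$,
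\[
\frac d{dx}\int\rho^2w^2\,dy+c\int\rho^2\frac{w_y^2}m\,dy\le C\int\rho^2(w^2+h^2)\,dy .
\]
The function $\p_x^kw$ satisfies the same inequality with additional terms on the right. These are controlled by the corresponding norms of lower $x$-derivatives, with $M+1$ in place of $M$. Apply Gronwall's inequality, induction on $k$ and the Sobolev embedding in $x$, and let $n\to\infty$. We obtain a solution of \eqref{w} with $w(x,0)=0$ and
\[
\sup_x\int_0^\infty(1+y)^{2M}\big(|\p_x^kw|^2+|\p_x^kw_y|^2/m\big)\,dy<\infty\qquad\text{for all }k,M .
\]
For $y\ge1$ the equation now gives smoothness and rapid decay of all derivatives.

For $y\le1$ let $z=w_y/u$. Then
\[
z_y=w_x+vz-\frac{u_{yy}}{u^2}w-h,\qquad\frac{w(x,y)}{y^2}=\int_0^1\theta\,\frac{u(x,\theta y)}{\theta y}\,z(x,\theta y)\,d\theta .
\]
Since $w,w_x=O(y)$ and $vz=(v/u)w_y$ is integrable, the first identity gives $z=O(1+|\log y|)$. The second gives the same bound for $w/y^2$, and hence for $z_y$. So $z$ is continuous up to $y=0$. The same argument applies to all $x$-derivatives. Each further use of the two identities gains one $y$-derivative. Thus $w/u^2\in\cS$, and $\varphi=u\int_0^yw/u^2$, restricted to $0\le x\le L$, has the required properties.
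\end{proof}

\noindent\textbf{Proof of Proposition \ref{construct}.}
Write $\kappa=\se$, and let $\Psi_e$ be the first sum in \eqref{series}. We take $\psi^{N+1}=-\phi^N(X,0)\chi(Y)$, and on the wall we impose
\begin{equation}\label{match}
\psi^{j+1}+\phi^j=0,\qquad\psi_Y^j+\phi_y^j=0\qquad(0\le j\le N).
\end{equation}
Then $\Us|_{Y=0}=0$. For $1\le j\le N$ we require, with $\psi^{-1}=0$,
\begin{equation}\label{outereq}
\cL_0\psi^j=\Delta^2\psi^{j-2}-\sum_{0<i<j}\{\psi^i,\Delta\psi^{j-i}\}.
\end{equation}
This gives $\|\cN(\Psi_e)\|\lesssim\kappa^{N+1}$.

Put $T=\kappa^{-1}\Psi_e(x,\kappa y)$, $\phi=\sum_j\kappa^j\phi^j$ and $\Delta_\kappa=\p_y^2+\kappa^2\p_x^2$. With brackets taken in $(x,y)$,
\begin{equation}\label{innereq}
\kappa\big(\cN(\Psi_s)-\cN(\Psi_e)\big)=\{T+\phi,\Delta_\kappa\phi\}+\{\phi,\Delta_\kappa T\}-\Delta_\kappa^2\phi .
\end{equation}
Since $\psi^0(x,0)=0$, the function $T$ is smooth up to $\kappa=0$, and its derivatives grow at most polynomially in $y$. So the right side of \eqref{innereq} is a smooth function of $\kappa\in[0,1]$ with values in $\cS$.

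The $j$-th Taylor coefficient $T^j$ of $T$ is $\psi^{j+1}(x,0)$ plus a polynomial in $y$ determined by $\psi^0,\dots,\psi^j$. By \eqref{match}, $T^0+\phi^0=\int_0^yu_p$. Hence the coefficient of $\kappa^0$ in \eqref{innereq} is $u_pu_{pxy}+v_pu_{pyy}-u_{pyyy}=0$. For $1\le j\le N$ the coefficient of $\kappa^j$ is
\[
\p_y\cP\big(\phi^j-\phi^j|_{y=0}\big)+h^j,
\]
where $h^j\in\cS$ is determined by $\psi^0,\dots,\psi^j$ and $\phi^0,\dots,\phi^{j-1}$.

We now proceed by induction on $j=1,\dots,N$. Lemma \ref{outer} gives a solution $\psi^j$ of \eqref{outereq} with $\psi^j(X,0)=-\phi^{j-1}(X,0)$. Lemma \ref{inner} gives $\varphi$ with $\cP\varphi=\int_y^\infty h^j$ and $\varphi_y(x,0)=-\psi_Y^j(x,0)$. We set $\phi^j=-\int_y^\infty\varphi_y$, so that $\phi^j-\phi^j|_{y=0}=\varphi$.

All coefficients of \eqref{innereq} up to order $N$ now vanish. Thus, with $\rho_\kappa$ bounded in $\cS$,
\[
\cN(\Psi_s)-\cN(\Psi_e)=\kappa^N\rho_\kappa(x,y)=-\kappa^{N+1}\p_Y\int_y^\infty\rho_\kappa .
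\]
This is $O(\kappa^{N+1})$ in $H^{-1}$, as required.\qed

\begin{thebibliography}{99}

\bibitem{AV} D. Alonso-Or\'an and J. J. L. Vel\'azquez, \emph{On the Grad--Rubin boundary value problem for the two-dimensional magneto-hydrostatic equations}, Math. Ann. 388 (2024); arXiv:2203.04062.

\bibitem{CWZ} Q. Chen, D. Wu and Z. Zhang, \emph{On the stability of shear flows of Prandtl type for the steady Navier--Stokes equations}, arXiv:2106.04173.

\bibitem{CE} A. Constantin and J. Escher, \emph{Analyticity of periodic traveling free surface water waves with vorticity}, Ann. of Math. 173 (2011), 559--568.

\bibitem{DM} A.-L. Dalibard and N. Masmoudi, \emph{Separation for the stationary Prandtl equation}, Publ. Math. IH\'ES 130 (2019).

\bibitem{GX} C. Gao and Z. Xin, \emph{Prandtl boundary layers in an infinitely long convergent channel}, arXiv:2308.03440.

\bibitem{GZ1} C. Gao and L. Zhang, \emph{On the steady Prandtl boundary layer expansions}, arXiv:2001.10700.

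\bibitem{GZ2} C. Gao and L. Zhang, \emph{Remarks on the steady Prandtl boundary layer expansions}, arXiv:2107.08372.

\bibitem{GM} D. G\'erard-Varet and Y. Maekawa, \emph{Sobolev stability of Prandtl expansions for the steady Navier--Stokes equations}, Arch. Ration. Mech. Anal. 233 (2019); arXiv:1805.02928.

\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, \emph{Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows}, Duke Math. J. 167 (2018), 2531--2631.

\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{Gri} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.

\bibitem{GI} Y. Guo and S. Iyer, \emph{Validity of steady Prandtl layer expansions}, Comm. Pure Appl. Math. 76 (2023); arXiv:1805.05891.

\bibitem{GI2} Y. Guo and S. Iyer, \emph{Steady Prandtl layer expansions with external forcing}, Quart. Appl. Math. 81 (2023), 375--411.

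\bibitem{GLMZ} Y. Guo, H. Li, X. Ma and M. Zhang, \emph{Validity of three-dimensional axisymmetric steady Prandtl expansion}, arXiv:2611.02492.

\bibitem{GN} Y. Guo and T. Nguyen, \emph{Prandtl boundary layer expansions of steady Navier--Stokes flows over a moving plate}, Ann. PDE 3 (2017); arXiv:1411.6984.

\bibitem{I} S. Iyer, \emph{Steady Prandtl layers over a moving boundary: nonshear Euler flows}, SIAM J. Math. Anal. 51 (2019); arXiv:1705.05936.

\bibitem{IM} S. Iyer and N. Masmoudi, \emph{Global-in-$x$ stability of steady Prandtl expansions for 2D Navier--Stokes flows}, arXiv:2008.12347.

\bibitem{JT} Z. Jia and T. Tao, \emph{Prandtl--Batchelor flow in a periodic channel with counter-moving walls}, arXiv:2611.34443.

\bibitem{KO} R. B. Kellogg and J. E. Osborn, \emph{A regularity result for the Stokes problem in a convex polygon}, J. Funct. Anal. 21 (1976), 397--431.

\bibitem{Mae} Y. Maekawa, \emph{On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane}, Comm. Pure Appl. Math. 67 (2014).

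\bibitem{MWWWW} A. L. Mazzucato, D. Wang, W. Wang, Y. Wang and W. Wei, \emph{Validity of steady Prandtl-type expansion in the half-plane with strong suction}, arXiv:2611.38309.

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{SC} M. Sammartino and R. E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II}, Comm. Math. Phys. 192 (1998).

\bibitem{SWZ} W. Shen, Y. Wang and Z. Zhang, \emph{Boundary layer separation and local behavior for the steady Prandtl equation}, arXiv:1904.08055.

\end{thebibliography}

\end{document}
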